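# Discrete uniformization converges on arbitrary meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bobenko, Pinkall and Springborn asked whether discrete conformal maps converge to conformal maps. This was known only for lattices and for meshes with uniformly well-shaped triangles. We prove convergence with no condition on shapes, degrees or spacing, for closed surfaces of every genus and for discrete Riemann maps. In particular, we prove the convergence conjecture of Luo, Luo, Rao and Zhao. The central result bounds the Cauchy–Riemann defect of every discrete conformal map between closed polyhedral surfaces, with an absolute constant.

## 1. Introduction

### Setting

A *polyhedral surface* $P$ is a closed connected oriented surface with a flat cone metric and a finite nonempty vertex set $V$ containing all cone points. Write $K_i$ for $2\pi$ minus the cone angle at $i$. The surface has a *Delaunay triangulation*, possibly with loops and multiple edges. This means that every edge has weight
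$$w_e=\tfrac12(\cot\alpha+\cot\beta)\ge0,$$
where $\alpha,\beta$ are the opposite angles. The *mesh* $\varepsilon(P)$ is the largest circumradius of a Delaunay triangle. It equals the largest distance from a point of $P$ to $V$ (see [BS]).

Regard each circumdisc as a Klein model of the hyperbolic plane. This makes $P\setminus V$ a cusped hyperbolic surface $\Sigma(P)$. An orientation-preserving homeomorphism $f:P\to P'$ is *discrete conformal* if it restricts to an isometry $\Sigma(P)\to\Sigma(P')$ [BPS, GLSW]. When the Delaunay triangulations correspond, this is Luo's vertex scaling $\ell'_{ij}=e^{(u_i+u_j)/2}\ell_{ij}$ [Lu], and $f$ is the piecewise projective map of [BPS].

On a Delaunay triangle with circumcentre $c$ and circumradius $R$, define the *height* $h(z)=\sqrt{R^2-|z-c|^2}$. The *conformal factor* of $f$ is $e^U=(h'\circ f)/h$. It extends continuously to the vertices, with $U(i)=u_i$.

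Let $\omega_1,\omega_2,\omega_3$ be the cube roots of unity, placed on the equator of $S^2$. The discrete uniformization theorems [Ri, Fi, GLSW, GGLSW, Sp] give a unique discrete conformal map $f:P\to Q$, with $Q$ as follows.

- **Genus 0.** $Q$ is a convex polyhedron, or a doubly covered polygon, inscribed in $Y=S^2$. Three chosen vertices go to the $\omega_j$.
- **Genus 1.** $Q=Y$ is a flat torus of area 1.
- **Genus at least 2.** There is a closed hyperbolic surface $Y$ with marked points. One obtains $Q$ by replacing each hyperbolic Delaunay triangle, placed on the hyperboloid, by the flat triangle in $\mathbb R^{2,1}$ with the same vertices.

Composing $f$ with central projection gives the *discrete uniformization map* $F:P\to Y$. In genus 0 this requires $0$ to lie strictly inside $Q$. Our proofs show that it does in the situations considered below.

### Previous results

The convergence question is posed in the introduction of [BPS]. The best previous answers are these.

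- Bücking [Bü] treated acute triangular lattices.
- Gu, Luo and Wu [GLW] treated discs and tori with uniformly regular triangulations.
- Wu and Zhu [WZ], and Luo, Wu and Zhu [LWZ], treated smooth closed surfaces, with an error linear in the mesh. They assume a uniform lower bound on the angles and a uniformly strict Delaunay condition.
- Luo, Sun and Wu [LSW] treated suitably chosen equilateral approximations of Jordan domains. Lin and Liu [LL] recently extended this to all equilateral approximations.

Convergence without regularity assumptions was known for circle packings [HS] and for discrete harmonic functions [GJN].

### New results

Let $\mathcal D(f)$ be the distance, in operator norm, from $df$ to the set of orientation-preserving similarities of ratio $e^U$. Thus $|\bar\partial f|\le\mathcal D(f)$.

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $f:P\to P'$ be any discrete conformal map, let $A,A'$ be the areas, and put*
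$$\tau=\frac{\varepsilon(P)^2}{A}\sum_{i\in V}|K_i-K_i'|.$$
*Then*
$$\int_P\mathcal D(f)\,dA\le C\sqrt{AA'}\,\bigl(\tau\log(2+1/\tau)\bigr)^{1/3}.$$

A quantitative comparison of discrete and classical conformality was asked for in [GLSW]. An example in §3 shows that a small mesh with merely bounded $\tau$ does not suffice.

Next let $M$ be a closed oriented Riemannian surface, smooth except possibly for finitely many Euclidean cone points. Let $\Phi:M\to Y$ be a conformal map onto the unit sphere, a flat torus of area 1, or a hyperbolic surface.

**Theorem B.** *Let $\varphi_n:M\to P_n$ be orientation-preserving $(1+o(1))$-bi-Lipschitz homeomorphisms onto polyhedral surfaces such that*
$$\varepsilon(P_n)^2\Bigl(1+\sum_i|K_i(P_n)|\Bigr)\to0 .$$
*Let $F_n:P_n\to Y_n$ be the discrete uniformization maps. In genus 0, normalize them at vertices whose preimages in $M$ tend to $\Phi^{-1}(\omega_j)$.*

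*Then there are $(1+o(1))$-bi-Lipschitz diffeomorphisms $\iota_n:Y_n\to Y$, equal to the identity in genus 0, such that $\iota_nF_n\varphi_n\to\Phi$ uniformly. Moreover $e^{U_n}\circ\varphi_n\to|d\Phi|$ in $L^1(M)$.*

*The hypotheses hold in each of the following cases.*

1. *$M$ is smooth, and $P_n$ is built from the edge lengths of any geodesic triangulations whose largest triangle diameter tends to $0$.*
2. *$M$ is polyhedral, and $P_n=M$ with any vertex sets for which $\varepsilon(P_n)\to0$.*

Now let $\Omega$ be a closed simple polygon and $V\subset\Omega$ a finite set containing its corners. Choose $z_1,z_2,z_3\in V\cap\partial\Omega$ in positive order. Map the double $P$ of $\Omega$ discretely conformally, with $z_j\mapsto\omega_j$, onto one of two targets:

- (i) the inscribed polyhedron above;
- (ii) the double of the triangle $\Delta$ with corners $\omega_j$, which is possible by [GLSW].

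By uniqueness these maps commute with the reflections. Restricting to $\Omega$, and projecting centrally and stereographically in case (i), gives a homeomorphism $F$ from $\Omega$ onto $\overline{\mathbb D}$ or $\Delta$. Case (i) is the discrete Riemann map of [BPS], with edge flips allowed. Case (ii) is the map of [LSW, LL].

Let $\Phi$ be the conformal map of $\Omega$ onto the same target with $\Phi(z_j)=\omega_j$, and put $\varrho=\operatorname{dist}(\Phi^{-1}(0),\partial\Omega)$.

**Theorem C.** *For all $\Lambda,\eta>0$ there is $\delta>0$ such that, whenever $\operatorname{area}\Omega\le\Lambda\varrho^2$ and $\varepsilon(P)\le\delta\varrho$,*
$$\sup_\Omega|F-\Phi|\le\eta .$$

Together with Radó's theorem on convergence of Riemann maps, this extends the theorem of [LL] from equilateral meshes to all meshes.

Finally, let $\Omega\subsetneq\mathbb C$ be any simply connected domain. Let $V\subset\Omega$ be closed and discrete, and suppose it meets both sides of every crosscut. By [LLRZ, Theorem 1.6] there is a closed discrete set $W\subset\mathbb D$ such that the hyperbolic convex hulls of $V\cup\Omega^c$ and $W\cup\mathbb D^c$ have isometric boundaries. An orientation-preserving isometry induces the *discrete Riemann mapping* $V\to W$.

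**Theorem D** ([LLRZ, Conjecture 1.7]). *Let $V_n$ be such sets, each containing a fixed point $z_0$, with every point of $\Omega$ within $\varepsilon_n\to0$ of $V_n$. Normalize the discrete Riemann mappings $f_n$ by $f_n(z_0)=0$. After suitable rotations, they converge locally uniformly to the Riemann map $(\Omega,z_0)\to(\mathbb D,0)$.*

We claim no rate for the uniform convergence in Theorems B–D, and we do not claim that the exponent in Theorem A is optimal.

The proofs rest on one identity. Along a path in a discrete conformal class, the cotangent Dirichlet energy equals a weighted kinetic energy of a field of unit vectors $N$ (Lemma 1). The change of $N$ controls $\mathcal D(f)$. The weight degenerates on badly shaped triangles, but the Delaunay condition alone makes the degenerate region small (Lemma 2).

## 2. The convex hull picture

### Known facts

We use the construction of Epstein and Penner [EP, Pe] and Akiyoshi's finiteness theorem [Ak]. See [GLSW, Sp, Ni] for their translation to discrete conformality.

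Identify the universal cover of $\Sigma=\Sigma(P)$ with the hyperboloid $\mathbb H\subset\mathbb R^{2,1}$. Let $\sigma$ be its metric and $\mu$ its area measure. Each lift $a$ of a vertex has a future lightlike vector $B_a$, and lifted Delaunay edges satisfy $\ell_{ab}^2=-2\langle B_a,B_b\rangle$.

For $v\in\mathbb R^V$, the closed convex hull of the points $e^{v_a}B_a$ meets the ray through $x\in\mathbb H$ in a set $[h_v(x),\infty)\,x$. The following hold.

- The points $h_v(x)x$, together with the vertices, form a surface tiled by spacelike polygons. Its quotient is a polyhedral surface $P_v$. The polygons are its Delaunay cells, and $h_v$ is its height.
- $P_0=P$. Every discrete conformal map from $P$ is, up to isometry, the radial projection $P_0\to P_u$ for some $u$. It is piecewise projective and Lipschitz.
- Only finitely many Delaunay decompositions occur as $v$ varies.

We identify all the $P_v$ by radial projection. Let $I_v\phi$ be the piecewise linear interpolation of $\phi\in\mathbb R^V$ on a Delaunay triangulation of $P_v$.

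The degree-one homogeneous extension of $1/h_v$ is the minimum of the linear forms that equal 1 on a face, so it is concave. Across a single edge, this concavity is equivalent to $w_e\ge0$. Hence on each face of $P_v$ the function $h_v/h_{v'}$ is concave, with value $e^{v_i-v'_i}$ at the vertex $i$. Therefore
$$h_v/h_{v'}\ge I_v(e^{v-v'}).\tag{1}$$
In particular $h_v$ is nondecreasing in $v$.

A face of circumradius $R$ lies in a support plane $\langle X,n\rangle=-R$ with $n\in\mathbb H$, so $h_v(n)\ge R$. Thus $\varepsilon(P_v)=\max h_v$, which is also nondecreasing in $v$.

The cotangent form of $P_v$ is
$$E_v(\phi,\psi)=\sum_{e=ij}w_e(\phi_i-\phi_j)(\psi_i-\psi_j)=\int\nabla I_v\phi\cdot\nabla I_v\psi\,dA_v .$$
We write $E_v(\phi)=E_v(\phi,\phi)$.

The Delaunay conditions are linear inequalities in the $e^{-v_i}$. So along a segment $v+t\phi$ the triangulation changes only finitely often. Between changes, the standard variation formulas for a Euclidean triangle give
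$$\frac d{dt}\langle K,\psi\rangle=E_{v+t\phi}(\phi,\psi),\qquad \frac{dA}{dt}=\frac12\sum_{e=ij} w_e\ell_e^2(\phi_i+\phi_j),\qquad\sum_e w_e\ell_e^2=2A.\tag{2}$$
Since $w_e\ge0$, the area of $P_v$ is nondecreasing in $v$.

### The unit vector field

The metric of $P_v$ is $g=h^2\sigma-dh^2$. Put $p=d\log h$ and $\nu=h/R$. On a face with normal $n$ we have $\nu=1/\cosh d(x,n)$ and $|p|_\sigma=\tanh d(x,n)$. So
$$N=(p,\nu)\in T_x^*\Sigma\oplus\mathbb R$$
is a unit vector, and $dA=h^2\nu\,d\mu$. Adding a constant to $v$ does not change $N$.

In the upper half-space model, the graph of $h$ over a triangle is an ideal triangle. Its hyperbolic metric is $\sigma$, and its Euclidean area element is $h^2d\mu$.

**Lemma 1.** *For a discrete conformal map $f:P\to P'$, almost everywhere*
$$|df|\,dA\le hh'\,d\mu,\qquad \mathcal D(f)\,dA\le C\,hh'\,|N-N'|\,d\mu.\tag{3}$$
*Along a segment $v_t=v+t\phi$, the path $t\mapsto N_t(x)$ is continuous and piecewise smooth for almost every $x$, and*
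$$|\nabla I_{v_t}\phi|^2\,dA_{v_t}=\nu_t\,|\dot N_t|^2\,d\mu.\tag{4}$$

*Proof.* In a $\sigma$-orthonormal frame, $g=h^2D^2$ with $D=\mathrm{Id}-pp^T/(1+\nu)$. The matrix $D$ has eigenvalues $1$ and $\nu$, and it is a Lipschitz function of $N$ on the closed upper hemisphere. In suitable orthonormal frames for $g$ and $g'$,
$$df=e^UD'D^{-1},\qquad df-e^U\mathrm{Id}=e^U(D'-D)D^{-1}.$$
Multiplying by $dA=h^2\nu\,d\mu$ gives (3).

Let $x$ avoid the edges of the finitely many triangulations that occur. At a transition time the two triangulations define the same function $h$ near $x$, so $N_t(x)$ is continuous.

In a fixed triangle write $x=\sum a_iB_i$. Then $1/h_{v_t}=\sum a_ie^{-v_{t,i}}$, and the numbers $h_{v_t}a_ie^{-v_{t,i}}$ are the barycentric coordinates. Hence $\partial_t\log h_{v_t}=I_{v_t}\phi$ and $\dot p=dI_{v_t}\phi$. Inverting $g=h^2(\sigma-p\otimes p)$ gives
$$|\dot p|_g^2\,dA=\bigl(|\dot p|^2+(p\cdot\dot p)^2/\nu^2\bigr)\,\nu\,d\mu .$$
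Since $\dot\nu=-p\cdot\dot p/\nu$, this is (4). ∎

**Lemma 2.** *On any polyhedral surface of mesh $\varepsilon$, for every Lipschitz $\chi\ge0$ and $0<\delta\le1$,*
$$\int_{\{\nu<\delta\}}\chi\,h^2\,d\mu\le\delta\Bigl(3\int\chi\,dA+\varepsilon\int|\nabla\chi|\,dA\Bigr).$$
*In particular $\int h^2d\mu\le3A$.*

*Proof.* On each Delaunay triangle consider the vector field $Z=\min(\nu,\delta)\,(z-c)$. It satisfies $|Z|\le\delta\varepsilon$. From $\nabla h=-(z-c)/h$ we get
$$\operatorname{div}Z=2\min(\nu,\delta)-\mathbf 1_{\{\nu<\delta\}}\,(1/\nu-\nu).$$
This is integrable, and $Z$ is bounded and locally Lipschitz away from the vertices. So the divergence theorem applies on each triangle.

Consider an edge of length $\ell$ with opposite angle $\alpha$. Its signed distance from $c$ is $d=\frac\ell2\cot\alpha$, and the outward normal component of $Z$ is
$$d\,\min\Bigl(\frac h{\sqrt{d^2+\ell^2/4}},\ \delta\Bigr).$$
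This is an odd nondecreasing function of $d$. The height $h$ is the same from both sides of the edge, and the Delaunay condition says $d_1+d_2\ge0$. So the two outward fluxes have nonnegative sum.

It follows that $\sum_T\int_T\operatorname{div}(\chi Z)\,dA\ge0$. Rearranging, and using $dA/\nu=h^2d\mu$, proves the lemma. ∎

**Lemma 3.** *Let $f:P\to P'$ be discrete conformal, let $\varepsilon=\varepsilon(P)$, and let $Z\subset\Sigma$ be measurable. Suppose that for almost every $x\in Z$ a path $N_t(x)$, $0\le t\le1$, joins $N(x)$ to $N'(x)$ in the upper hemisphere, and that*
$$\int_Z\int_0^1\nu_t|\dot N_t|^2\,dt\,d\mu\le\mathcal E .$$
*Then for $0<\delta\le1$,*
$$\int_Zhh'\,|N-N'|\,d\mu\le6\delta\sqrt{AA'}+10\,\varepsilon\sqrt{A'\mathcal E/\delta}.$$

*Proof.* Put $\theta=|N-N'|\le2$, $m=\max(\nu,\nu')$ and $e(x)=\int_0^1\nu_t|\dot N_t|^2dt$. By Cauchy–Schwarz and Lemma 2, the set $\{m<\delta\}$ contributes at most $6\delta\sqrt{AA'}$.

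Follow the path from the endpoint where $\nu_t=m$. It travels a distance at least $\min(\theta,m/2)\ge\theta m/4$ while $\nu_t\ge m/2$. Hence $e\ge m^3\theta^2/32$. Also $h=R\nu\le\varepsilon m$. So on $\{m\ge\delta\}$ we have $h\theta\le\varepsilon\sqrt{32e/\delta}$. Now apply Cauchy–Schwarz and $\int h'^2d\mu\le3A'$. ∎

## 3. Proof of Theorem A

The statement is invariant under rescaling either surface, so assume $A=A'=1$. Write $P'=P_u$. By (3) and Lemma 2 the left side is bounded, so we may assume $\tau\le1$.

We have no bound on $u$. We therefore truncate it, as is done for elliptic equations with measure data [BG]. For $k\ge1$ put
$$a=\min(u,-k),\qquad b=\min(u,k),\qquad\phi=b-a\in[0,2k].$$

**Step 1: the energy between $a$ and $b$.** Join $0$ to $a$, then $a$ to $b$, then $b$ to $u$, by segments. Each of the three velocities is a nondecreasing function of $u$, and so is $\phi$. Since all weights are nonnegative, each velocity pairs nonnegatively with $\phi$ under every form $E_v$. By (2),
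$$\int_0^1E_{a+t\phi}(\phi)\,dt\le\langle K'-K,\phi\rangle\le2k\sum_i|K_i-K_i'|.\tag{5}$$

**Step 2: the lower truncation.** Put $v=a+k=\min(u+k,0)$. Then $N_v=N_a$, $h_v\le h$, and $P_v$ has area at most 1. Let $\beta=I_v(\mathbf 1_{\{u<-k\}})$. Applying (1) with $v'=0$ and with $v'=u+k$ gives
$$(1-\beta)\,h\le h_v\le h,\qquad \beta\,e^kh'\le h_v.$$
The set $\{\beta=0\}$ is a union of triangles up to a null set, and $h_v=h$ on it. So $N_a=N$ almost everywhere on this set.

We show that its complement is small. Let $0<s\le\frac12$. On $\{\beta\ge s\}$ we have $h'\le e^{-k}h/s$, so
$$\int_{\{\beta\ge s\}}hh'\,d\mu\le3e^{-k}/s .$$
The set $\{0<\beta<s\}$ occupies at most a fraction $2s$ of each triangle of $P_v$, and $h\le2h_v$ on it. Split it according to whether $\nu_v<\sqrt s$, and apply Lemma 2 to $P_v$:
$$\int_{\{0<\beta<s\}}h^2\,d\mu\le4\int_{\{0<\beta<s\}}\frac{dA_v}{\nu_v}\le4\Bigl(3\sqrt s+\frac{2s}{\sqrt s}\Bigr)=20\sqrt s .$$
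Use Cauchy–Schwarz and take $s=e^{-4k/5}$. We obtain
$$\int_{\{N_a\ne N\}}hh'\,d\mu\le Ce^{-k/5}.\tag{6}$$

**Step 3: the upper truncation.** Since $b=u+\min(-u+k,0)$, Step 2 applied to $f^{-1}$ gives the same bound on $\{N_b\ne N'\}$.

**Step 4: conclusion.** On $Z=\{N_a=N,\ N_b=N'\}$, apply Lemma 3 to the path $N_{a+t\phi}$, using (4) and (5). Off $Z$, use Steps 2 and 3. By (3),
$$\int\mathcal D(f)\,dA\le C\bigl(e^{-k/5}+\delta+\sqrt{k\tau/\delta}\,\bigr).$$
Take $k=2\log(e/\tau)$ and $\delta=\min(1,(k\tau)^{1/3})$. If $\tau=0$, let $k\to\infty$ and $\delta\to0$ instead. ∎

**Example.** Fix $0<c<1$ and take the isosceles trapezoid with sides $1,1,1,c$. It contains its circumcentre. Glue a $2n\times2n$ array of copies, by reflections, into a torus. Then $\varepsilon^2/A\to0$, while $\tau$ for the uniformization map does not depend on $n$.

Scaling by $e^{u}=1/c$ at the ends of the short sides turns every trapezoid into a $1\times c^{-1/2}$ rectangle. So the discrete uniformization is a rectangular torus of aspect ratio $c^{-1/2}$.

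The classical aspect ratio is the extremal distance between the parallel sides of the trapezoid. The segments directed at its apex show that this is at most $\log(1/c)/(1-c)<c^{-1/2}$. So the two marked conformal structures stay a fixed distance apart.

## 4. Closed surfaces

We first prove a version of the Courant–Lebesgue lemma.

**Lemma 4.** *Let $f:P\to P'$ be discrete conformal. Let $\rho\ge0$ be 1-Lipschitz on $P$, with $\operatorname{area}\{\rho<t\}\le\Lambda t^2$ for all $t$. If $r\ge\varepsilon(P)$ and $s\ge2r$, then a positive-measure set of $t\in[r,s]$ satisfies*
$$\operatorname{length}f(\{\rho=t\})\le C\sqrt{\Lambda A'/\log(s/r)} .$$

*Proof.* Apply Lemma 2 with $\delta=1$ and a cutoff equal to 1 on $\{\rho\le t\}$ and 0 on $\{\rho\ge2t\}$. This gives $\int_{\{\rho<t\}}h^2d\mu\le16\Lambda t^2$ for $t\ge\varepsilon(P)$. Summing over dyadic annuli,
$$\int_{\{r<\rho<s\}}h^2\rho^{-2}\,d\mu\le C\Lambda\log(s/r).$$
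The coarea formula, (3) and Cauchy–Schwarz now give
$$\int_r^s\operatorname{length}f(\{\rho=t\})\,\frac{dt}t\le\int_{\{r<\rho<s\}}\frac{hh'}\rho\,d\mu\le C\sqrt{\Lambda A'\log(s/r)}.\qquad∎$$

**Lemma 5.** *The faces of the models $Q$ are Delaunay, and $\sum|K_i(Q)|=2\pi|\chi(Q)|$. In genus at least 2 we have $K_i(Q)<0$ and*
$$\operatorname{area}Q\le2\pi|\chi(Q)|\,(1+\varepsilon(Q)^2).$$
*In that case the central projection is $(1+o(1))$-bi-Lipschitz as $\varepsilon(Q)\to0$.*

*Proof.* Genus 1 is trivial. In genus 0 all $K_i$ are nonnegative, and the convex body contains $0$ because it contains the $\omega_j$. At an edge with midpoint $m$, let $e_1,e_2$ be the unit vectors perpendicular to the edge that point into the two faces. Circumcentres are orthogonal projections of $0$, so $d_1+d_2=\langle-m,e_1+e_2\rangle$. This is nonnegative because $0$ lies in the dihedral wedge.

In higher genus, let $s_1,s_2$ be the signed hyperbolic distances from an edge to the adjacent circumcentres. The hyperbolic Delaunay condition is $s_1+s_2\ge0$. The corresponding distances in $Q$ are $d_j=\cosh(l/2)\sinh s_j$, where $l$ is the hyperbolic edge length. Hence $d_1+d_2\ge0$.

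Cut each triangle into signed right triangles spanned by a vertex, an edge midpoint and the circumcentre. Central projection preserves the right angle and the angle at the circumcentre. By Gauss–Bonnet, $-K_i(Q)$ is therefore the area of the hyperbolic Voronoi cell of $i$.

Finally, a face with hyperbolic circumradius $r$ has circumradius $\sinh r$. Its points are $sy$ with $y\in\mathbb H$ and $1\le s\le\cosh r$. Its metric is $s^2g_{\mathbb H}-ds^2$, and $|d\log s|\le\tanh r$. This gives the remaining claims. ∎

**Lemma 6.** *Let $\Gamma\subset Q$ be a Jordan curve of length at most $\lambda$.*

*(a) If $Q$ is a model of positive genus and $\Gamma$ bounds a disc, that disc has diameter at most $\lambda$.*

*(b) Let $Q$ be the boundary of a convex polyhedron, or a doubly covered convex polygon, that lies in the closed unit ball and contains the $\omega_j$. If one side of $\Gamma$ contains two of the $\omega_j$, the other side has Euclidean diameter $o(1)$ as $\lambda\to0$, uniformly in $Q$.*

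*Proof.* Fix $q\in\Gamma$.

(a) Lift to the universal cover, which is CAT(0) with extendable geodesics. Extend the geodesic from $q$ through a point of the disc until it meets $\Gamma$. This shows that the point is within $\lambda/2$ of $q$.

(b) The intersection of $Q$ with an open half-space is connected. So two points of $Q$ lie on the same side of $\Gamma$ if the segment joining them misses $\overline B(q,\lambda)$. If $y$ lies on the side opposite to $\omega_1$ and $\omega_2$, both segments $[y,\omega_1]$ and $[y,\omega_2]$ must therefore meet this ball.

If the claim failed, a limit would give a point $q\ne y$ on both segments. Then one of $\omega_1,\omega_2$ would lie strictly between $y$ and the other. This contradicts strict convexity of the unit ball. ∎

### Proof of Theorem B

Write $f_n:P_n\to Q_n$ for the discrete conformal maps, $A'_n=\operatorname{area}Q_n$ and $\varepsilon_n=\varepsilon(P_n)$.

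**Equicontinuity.** Fix a smooth metric on $M$ that is bi-Lipschitz to the given one. Let $\rho$ be a small fixed multiple of the distance from a point in this metric, transported to $P_n$. For small $r\ge\varepsilon_n$, Lemma 4 gives a disc between $\{\rho<r\}$ and $\{\rho\le\sqrt r\}$ whose boundary has an image of length at most $C\sqrt{A_n'/\log(1/r)}$.

In genus 0 and 1 we have $A'_n\le4\pi$. In higher genus take $r=2\varepsilon_n$, so that the disc contains a vertex. Lemma 6(a) gives $\varepsilon(Q_n)^2=o(A_n')$. Lemma 5 then shows that $A_n'$ is bounded and $\varepsilon(Q_n)\to0$.

By Lemma 6, the maps $f_n\varphi_n$ are therefore equicontinuous in every genus.

In genus 0 it follows that every point of $Q_n$ is within $o(1)$ of a vertex, hence of $S^2$. The convex body contains $0$, so it contains a ball of radius $1-o(1)$ about $0$. Thus in every genus the projection $Q_n\to Y_n$ is $(1+o(1))$-bi-Lipschitz.

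**The limit.** The surfaces $Y_n$ have bounded diameter and fixed area. By the collar lemma and the compactness theorems of Mahler and Mumford, every subsequence has a further subsequence with orientation-preserving $(1+o(1))$-bi-Lipschitz diffeomorphisms $\iota_n:Y_n\to Y_\infty$. We may also assume that $G_n=\iota_nF_n\varphi_n$ converges uniformly to a map $G$, which has degree one.

By (3) and Lemma 2, $\int|df_n|\,dA$ is bounded. By Theorem A and Lemma 5, $\int\mathcal D(f_n)\,dA\to0$. Hence $\int_M|\bar\partial G_n|\to0$. Weyl's lemma shows that $G$ is holomorphic, the cone points being removable.

Since $G$ has degree one, it is biholomorphic. So $G=\Phi$ after identifying $Y_\infty$ with $Y$ by an isometry. In genus 0 the normalization gives $G=\Phi$ directly. As this applies to every subsequence, the $\iota_n$ can be chosen for the whole sequence.

**Conformal factors.** Let $s_n$ be the square root of the Jacobian of $G_n$. Both $e^{U_n}\circ\varphi_n$ and $|dG_n|$ differ from $s_n$ by $o(1)$ in $L^1$. By lower semicontinuity, every weak $L^2$ limit $s$ of $s_n$ satisfies $s\ge|d\Phi|$. Also $\int s_n^2=\operatorname{area}Y=\int|d\Phi|^2$. Hence $s_n\to|d\Phi|$ in $L^2$.

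**The two special cases.** Case 2 is immediate. For case 1, consider a geodesic triangle of diameter at most $\delta$. Let $o$ be a vertex and $\gamma(s)$, $0\le s\le a$, the opposite side. Let $\rho(s)=d(o,\gamma(s))$, and put
$$\rho'=\cos\beta,\qquad y=\rho^2/2,\qquad q=\rho\sin\beta .$$
Then $q^2=2y-y'^2$. Hessian comparison gives $y''=1+O(q^2)$, with constants depending only on $M$. So $(q^2)'=O(\delta q^2)$, and $q$ is constant up to a factor $1+O(\delta^2)$.

Use bars for the Euclidean triangle with the same side lengths. There $\bar y''=1$, and $\bar y=y$ at both endpoints. Hence
$$y'-\bar y'=O(q^2a),\qquad y-\bar y=O(q^2a^2),\qquad\bar q=q\,(1+O(\delta^2)).$$
Parametrize both triangles by $(t,s)\mapsto\exp_o(t\exp_o^{-1}\gamma(s))$. By the Gauss lemma and Rauch comparison, the metrics are
$$g=2y\,dt^2+2ty'\,dt\,ds+t^2(1+O(q^2))\,ds^2,$$
$$\bar g=2\bar y\,dt^2+2t\bar y'\,dt\,ds+t^2ds^2 .$$
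On $\bar g$-unit vectors, $|dt|\le1/\bar q$ and $|t\,ds|\le\delta/\bar q$. So $g=(1+O(\delta^2))\bar g$, whatever the shape of the triangle. The resulting maps are isometric on edges, so they glue to give $\varphi_n$.

At an endpoint of $\gamma$ we have $\cos\beta-\cos\bar\beta=O(q^2a/\rho)$, and both sines are comparable to $\bar q/\rho$. Thus $\beta-\bar\beta=O(\bar qa)$, where $\bar qa$ is twice the area of the Euclidean triangle. Summing over all corners shows that $\sum_i|K_i(P_n)|$ is bounded. ∎

## 5. Limits of planar discrete conformal maps

The boundary of a domain can carry arbitrarily much curvature, so for Riemann maps we need a local result.

A *planar Delaunay mesh* is a finite edge-to-edge family of triangles in $\mathbb C$ with no vertex inside a circumdisc. An orientation-preserving embedding $f:O\to\mathbb C$ of an open set is *planar discrete conformal* if:

- $O$ and $f(O)$ are covered by planar Delaunay meshes;
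- $f$ matches their vertices and is a local isometry of their Klein metrics.

An ideal triangle in $O$ can be developed into $\mathbb R^{2,1}$ as in §2. On it, the homogeneous extensions of $1/h$ and $1/h'$ are piecewise linear and concave. At each vertex $h'/h$ has a limit $e^{u_i}$.

The next lemma follows Ahlfors's proof of the Schwarz lemma. For related discrete maximum principles see [DW]. An envelope formula for angles, like the one below, is also used in [LL].

**Lemma 7.** *Let $f:O\to\mathbb C$ be planar discrete conformal. Suppose that $O$ contains $\mathbb D$ and every source triangle with a vertex in $\mathbb D$. Suppose that all closed target circumdiscs lie in $\mathbb D$. Then at every vertex $z_i\in\mathbb D$,*
$$e^{u_i}(1-|z_i|^2)\le1-|f(z_i)|^2 .$$

*Proof.* In the upper half-space put $S(z,t)=(1-|z|^2-t^2)/t$. This is twice the hyperbolic sine of the signed distance to the hemisphere over $\mathbb D$, so it is linear in the hyperboloid model of $\mathbb H^3$. Let $S_0$ and $S_1$ be its restrictions to the graphs of $h$ and $h'$, both regarded as functions on the source.

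On a source triangle, $hS_0$ is affine. We claim that $hS_1$ is concave there. It is piecewise affine, so it suffices to examine a geodesic crossing a target edge. Its velocity in $\mathbb H^3$ jumps by a nonnegative multiple of $n_1+n_2$, where the $n_j$ are the upward unit normals of the two faces. The number $dS(n_j)$ is constant on the corresponding hemisphere, and it is negative at the top. So the derivative of $S_1$ jumps down, which proves the claim.

Let $q$ be the maximum of $e^{u_j}(1-|z_j|^2)/(1-|f(z_j)|^2)$ over the vertices in $\mathbb D$, attained at $z_i$. Suppose $q>1$. We have $hS_0\le q\,hS_1$ at all vertices of the triangles at $z_i$; at vertices outside $\mathbb D$ the left side is nonpositive. By concavity, $S_0\le qS_1$ on these triangles. Also $S_0/S_1\to q$ at $z_i$.

Apply Möbius maps that send $z_i$ and $f(z_i)$ to $\infty$, and send the two unit discs to the exteriors of circles about $0$. Give the source circle radius 1. Choose the radius $\kappa$ of the target circle so that the isometry of the cusps preserves Euclidean height.

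Near $\infty$ the two graphs become vertical prisms over convex polygons $\gamma_0,\gamma_1$ with a common arclength parameter. Each polygon bounds the image of the complement of the circumdiscs at the vertex. In particular $0$ lies inside $\gamma_1$. At height $t$,
$$S_0=\frac{|\gamma_0|^2+t^2-1}t,\qquad S_1=\frac{|\gamma_1|^2+t^2-\kappa^2}{\kappa t}.$$
Hence $\kappa=q$ and $|\gamma_0|^2-1\le|\gamma_1|^2-q^2$. So $|\gamma_0|<|\gamma_1|$ everywhere.

We may assume that $0$ also lies inside $\gamma_0$. Otherwise, for this polygon, move the origin to the nearest point of its convex hull and then slightly inside. This preserves the strict inequality.

Now roll a supporting line around a convex polygon $\gamma$ of length $L$ that surrounds $0$. Let $e_\alpha$ be its direction, $d$ its distance from $0$, and $\gamma(s)$ a contact point. Put $\xi=s-\langle\gamma(s),e_\alpha\rangle$. Then $d\xi/d\alpha=d$ and $d^2=|\gamma(s)|^2-(s-\xi)^2$.

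For fixed $\xi$, the last expression is a concave piecewise linear function of $s\in\mathbb R$, with supergradient $0$ at the contact point. Therefore
$$2\pi=\int_0^L\Bigl(\max_{s\in\mathbb R}\bigl[\,|\gamma(s)|^2-(s-\xi)^2\,\bigr]\Bigr)^{-1/2}d\xi .$$
This cannot hold for both $\gamma_0$ and $\gamma_1$. So $q\le1$. ∎

**Proposition 8.** *Let $f_n:O\to\mathbb C$ be planar discrete conformal, with the largest source and target circumradii tending to $0$. If $f_n$ converges uniformly to an injective map $G$, then $G$ is holomorphic.*

*Proof.* The set $G(O)$ is open, and $f_n^{-1}\to G^{-1}$ locally uniformly. Apply Lemma 7 to $f_n$ and $f_n^{-1}$, after restricting and rescaling. This shows that the scale factors are locally bounded for large $n$. Since the claim is local, assume that $\overline B(0,4)\subset O$ and that $|u_i|\le L$ on this disc.

**Passing to a closed surface.** Let $P$ be the torus $\mathbb C/10\mathbb Z[i]$. Give it the source vertices in $B(0,4)$, and further vertices outside this disc so that $\varepsilon=\varepsilon(P)\to0$. Put $u=0$ at the new vertices. For large $n$, the Delaunay cells of $P$ that meet $B(0,3)$ are those of the source.

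Any two points $X,Y$ of the lifted surface $P_0\subset\mathbb R^{2,1}$ satisfy
$$d_P(X,Y)^2\le\langle X-Y,X-Y\rangle\le-2\langle X,Y\rangle.\tag{7}$$
Indeed, the plane through $0,X,Y$ cuts the surface in a path of spacelike segments that all point to the same side. The first inequality is then the reversed triangle inequality in $\mathbb R^{1,1}$.

Two points of a face of circumradius $R$ satisfy $-\langle X,Y\rangle\le2R^2$. For $0\le t\le1$ we have $e^{-L}h\le h_{tu}\le e^Lh$. So (7) has two consequences:

- every face of $P_{tu}$ has diameter at most $2e^{2L}\varepsilon$ in $P$;
- every edge $ij$ of $P_{tu}$, of length $\ell$, satisfies $d_P(i,j)\le e^L\ell$.

Let $x\in B(0,2)$. For large $n$, the face of $P_u$ containing $x$ lies in $B(0,3)$. On this face $h_u/h'$ is concave and equals 1 at the vertices, so $h_u(x)\ge h'(x)$. The target triangle containing $f_n(x)$ also has its preimage in $B(0,3)$, and the same argument gives $h'(x)\ge h_u(x)$.

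Thus $P_u$ agrees with the target on $B(0,2)$. In particular it is flat there.

**The energy bound.** Let $\eta$ be 1-Lipschitz on $P$, equal to 1 on $B(0,1)$ and to 0 outside $B(0,2)$. By (2),
$$\int_0^1E_{tu}(u,\eta^2u)\,dt=\langle K(P_u)-K(P),\eta^2u\rangle=0 .$$
On every edge we have the identity
$$(u_i-u_j)(\eta_i^2u_i-\eta_j^2u_j)=(\eta_iu_i-\eta_ju_j)^2-u_iu_j(\eta_i-\eta_j)^2 .$$
Together with $\sum w_e\ell_e^2=2\operatorname{area}P_{tu}\le200\,e^{2L}$, it gives
$$\int_0^1E_{tu}(\eta u)\,dt\le200\,L^2e^{4L}.$$
For large $n$, we have $\eta=1$ on every face of $P_{tu}$ that meets $Z=B(0,\frac12)$. So by (4), Lemma 3 applies to $Z$ with bounded $\mathcal E$. Taking $\delta=\varepsilon^{2/3}$ gives $\int_Z|\bar\partial f_n|\,dA=O(\varepsilon^{2/3})$. By Weyl's lemma, $G$ is holomorphic on $Z$. ∎

## 6. Discrete Riemann maps

### Proof of Theorem C

Take any sequence of polygons $\Omega_n$ with $\Phi_n^{-1}(0)=0$, $\varrho=1$, area at most $\Lambda$, and $\varepsilon(P_n)\to0$. It suffices to find a subsequence along which $\sup|F_n-\Phi_n|\to0$. Let $f_n:P_n\to Q_n$ be the discrete conformal map of the double.

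Let $\psi_n:\overline{\mathbb D}\to\Omega_n$ be the conformal map with $\omega_j\mapsto z_j$. In both cases $\psi_n(0)=0$. Use $\psi_n$ on both sheets to identify $P_n$ with $S^2$, and let $\Pi_n:S^2\to\Omega_n$ be the folding map. Two classical facts hold uniformly in $n$ (see [Po]).

- **(W1)** For every $\lambda>0$ there is $r>0$ such that each point of $S^2$ is the centre of a circle, of radius in $[r,\lambda]$, whose $\Pi_n$-image has length at most $\lambda$. This is the length–area lemma.
- **(W2)** Connected sets $E\subset S^2$ satisfy $\operatorname{diam}E\le C(\operatorname{diam}\Pi_nE)^{1/2}$. This follows from Koebe's distortion theorem and Beurling's projection theorem.

**Equicontinuity.** Fix a small $\lambda$ and a circle $\gamma$ as in (W1), so that $\Pi_n\gamma\subset B(x,\lambda)$ for some $x$. Apply Lemma 4 to $\rho=|\Pi_n-x|$, which satisfies $\operatorname{area}\{\rho<t\}\le2\pi t^2$. We obtain a generic $t\in[\lambda,\sqrt\lambda]$ for which $\{\rho=t\}$ is a finite union of disjoint Jordan curves, with total image length $O(\log(1/\lambda)^{-1/2})$.

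By (W2), the component of $\{\rho<t\}$ containing $\gamma$ is small in $S^2$. Its outer boundary is therefore a small Jordan curve that surrounds $\gamma$ and has at least two of the $\omega_j$ outside. By Lemma 6(b), the inside of this curve has a small image.

So the maps $f_n:S^2\to\mathbb R^3$ are equicontinuous. By (W2) the vertices become dense in $S^2$. As in §4, it follows that $\varepsilon(Q_n)\to0$, and that in case (i) the projection $Q_n\to S^2$ is defined and $(1+o(1))$-bi-Lipschitz.

Along a subsequence, $F_n\psi_n\to G$ uniformly on $\overline{\mathbb D}$. The map $G$ is onto the target and fixes the $\omega_j$.

**Injectivity.** Suppose $G(\zeta)=G(\zeta')$ with $\zeta\ne\zeta'$. Then $f_n(\zeta)$ and $f_n(\zeta')$ tend to a common point $y\in\mathbb R^3$. Apply Lemma 4 to $f_n^{-1}$ and $\rho=|\cdot-y|$, with $t\in[\lambda,\sqrt\lambda]$. Convexity gives $\operatorname{area}\{\rho<t\}\le4\pi t^2$.

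For small $\lambda$ and large $n$, the two image points lie in one component of $\{\rho<t\}$, and two of the $\omega_j$ lie in one component of $\{\rho>t\}$. So a single Jordan curve in $\{\rho=t\}$ separates the first pair from the second. Its preimage is short in $P_n$, hence small in $S^2$ by (W2). An arbitrarily small curve cannot separate $\{\zeta,\zeta'\}$ from two of the $\omega_j$. So $G$ is injective.

**Conformality.** By Koebe's theorem we may assume that $\psi_n$ converges locally uniformly in $\mathbb D$ to a univalent map $\psi$. Then $F_n\to G\psi^{-1}$ locally uniformly on $\psi(\mathbb D)$, and this limit takes values in the interior of the target.

Away from the boundary, the Delaunay triangles of $P_n$ form planar Delaunay meshes. So do those of $Q_n$ in case (ii). In case (i), stereographic projection of the vertices gives a planar Delaunay mesh with the same hyperbolic metric, by Möbius invariance. The corresponding planar discrete conformal map differs from $F_n$ by $o(1)$.

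Proposition 8 shows that $G\psi^{-1}$ is holomorphic. So $G$ is the conformal map that fixes the $\omega_j$. That is, $G=\Phi_n\psi_n$ for every $n$, and $\sup|F_n-\Phi_n|\to0$. ∎

### Proof of Theorem D

Every disc in $\Omega\setminus V_n$ has radius at most $\varepsilon_n$. So the boundary of the source hull is the graph over $\Omega\setminus V_n$ of a locally Lipschitz function $h\le\varepsilon_n$, namely the upper envelope of the hemispheres over these discs. Likewise the target is the graph of a function $h'\le1$ over $\mathbb D\setminus W_n$. Through vertical projection, the isometry extends $f_n$ to a homeomorphism $\Omega\to\mathbb D$.

The formula $|dz|^2=h^2\sigma-dh^2$ holds almost everywhere, and hence so does the first inequality in (3).

Luo and Wu [LW, Theorem 4.1] proved that the boundary of a hyperbolically convex set in the Poincaré ball has Euclidean area at most an absolute constant. After a Möbius change of coordinates this gives
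$$\int_{B(x,t)}h^2\,d\mu\le Ct^2\quad\text{for }t\ge\sup h,$$
and likewise for $h'$. The proof of Lemma 4 therefore applies. For $x\in\mathbb C$, $r\ge\varepsilon_n$ and $s\ge2r$, some $t\in[r,s]$ satisfies
$$\operatorname{length}f_n\bigl(\partial B(x,t)\cap\Omega\bigr)\le C/\sqrt{\log(s/r)}.\tag{8}$$

**Control of $f_n$.** Applying (8) to small circles inside $\Omega$ shows that the $f_n$ are equicontinuous on compact sets.

If $z$ is close to $\partial\Omega$, apply (8) to small circles about a nearest boundary point. If $|z|$ is large, apply it to large circles about $z_0$. In either case an arc of the chosen circle is a crosscut separating $z$ from $z_0$. Its image is a short crosscut of $\mathbb D$ separating $f_n(z)$ from $0$. Hence for every $\eta>0$ there is a compact set $K\subset\Omega$ such that
$$|f_n|>1-\eta\quad\text{on }\Omega\setminus K,\text{ for all large }n.\tag{9}$$

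Equicontinuity and (9) show that every point of $\mathbb D$ is within $o(1)$ of $W_n\cup\partial\mathbb D$. So $\sup h'\to0$.

**Control of $f_n^{-1}$.** The area bound also gives $\int h^2(1+|z|^2)^{-2}d\mu\le C$. So (8) holds for $f_n^{-1}$ when $r\ge\sup h'$, with lengths measured in the spherical metric.

A spherically short Jordan curve in $\Omega$ bounds a small disc in $\Omega$, because its other side contains the nondegenerate continuum $\widehat{\mathbb C}\setminus\Omega$. Thus the $f_n^{-1}$ are equicontinuous on compact sets.

A sufficiently short crosscut of $\Omega$ misses any given connected compact set $K\ni z_0$. Using small circles centred on $\partial\mathbb D$, we conclude that the sets $f_n(K)$ stay in a compact subset of $\mathbb D$.

**The limit.** By these statements and (9), every subsequence has a further subsequence along which $f_n$ and $f_n^{-1}$ converge locally uniformly to mutually inverse homeomorphisms $G:\Omega\to\mathbb D$ and $G^{-1}$.

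Both heights tend uniformly to $0$. So over compact sets, for large $n$, both graphs consist of finitely many ideal polygons over planar Delaunay cells whose circumradii tend to $0$. By Proposition 8, $G$ is holomorphic.

Since $G(z_0)=0$, the map $G$ is a rotation of the Riemann map. This holds for every subsequential limit, which proves the theorem. ∎
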